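\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newtheorem*{remark}{Remark}
\newtheorem*{claim}{Claim}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\mpsc}{\mathcal{M}^{+}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\pinp}{\mathrm{Pin}^+}
\DeclareMathOperator{\psc}{PSC}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title[Positive scalar curvature in dimension four]{Positive scalar curvature in dimension four: moduli spaces with infinitely many components}
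\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give closed $4$--manifolds for which the moduli space of positive scalar curvature (psc) metrics modulo diffeomorphism has infinitely many components. Earlier constructions gave $N$ components on a manifold depending on $N$. If $M$ is any psc $\pinp$ $4$--manifold whose fundamental group contains an orientation-reversing involution, then $M\cs (S^2\times S^2)$ is an example, and its psc metrics realize every value of the eta invariant that bordism permits. This applies to $M=\RP^4$. Orientable examples include $(S^1\times S)\cs 3(S^2\times S^2)$ for every spherical space form $S\ne S^3$. We also find an orientable $4$--manifold with finite fundamental group whose moduli space is disconnected.
\end{abstract}

\maketitle

\section{Introduction}

The metrics of positive scalar curvature (psc) on a closed manifold $X$ form a space $\psc(X)$, and their isometry classes form the moduli space $\mpsc(X)=\psc(X)/\diff(X)$. For an orientable $3$--manifold the moduli space is connected or empty \cite{marques}. From dimension five on, torsion in the fundamental group often forces it to have infinitely many components \cite{bg,ps,mrs}. The proofs construct metrics on manifolds bordant to $X$, tell them apart by eta invariants, and cancel handles to bring them back to $X$. The last step is not available in dimension four.

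Ruberman \cite{ruberman} found two kinds of disconnectedness in this dimension. He used Seiberg--Witten theory to show that $\psc(X)$ can have infinitely many components, and eta invariants to obtain, for each $N$, a manifold for which $\mpsc(X)$ has at least $N$ components. The first result has been extended to spin manifolds and higher homotopy groups by Auckly and Ruberman \cite{ar}, and Kang, Park and Taniguchi \cite{kpt} have recently shown that $\psc(S^4)$ is disconnected. In these works the different components contain pull-backs of a single metric, so they become one in the moduli space. The second result was extended to orientable manifolds by Mrowka, Ruberman and Saveliev \cite[Section~9]{mrs}, who add to $S^1\times S$, with $S$ a spherical space form, a number of copies of $S^2\times S^2$ depending on $N$. The infinitely many psc bordism classes found in \cite{krs,psz} likewise live on varying $4$--manifolds. Both \cite{mrs} and \cite{krs} point out that their conclusions are weaker in dimension four for this reason. As far as we know, no closed $4$--manifold has been shown to have a moduli space with infinitely many components.

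We show that such manifolds are plentiful. Let $M$ be a closed $\pinp$ $4$--manifold with a psc metric, and suppose that $\pi_1(M)$ contains an orientation-reversing element of order two. Theorem~\ref{nonor} states that $\mpsc(M\cs (S^2\times S^2))$ has infinitely many components, and determines the set of eta invariants of psc metrics on this manifold. The smallest example is $\RP^4\cs(S^2\times S^2)$. Theorem~\ref{general} gives infinitely many components after four stabilizations when the element has any finite order. It also treats spin manifolds. For instance, if $S\neq S^3$ is a spherical space form and $N$ is any closed spin psc $4$--manifold, then three stabilizations of $(S^1\times S)\cs N$ suffice, and two suffice if $|\pi_1(S)|$ is even.

The metrics come from circle bundles over lens spaces, as in \cite{gilkey,ruberman}, and it is easy to make their eta invariants unbounded. The difficulty is to place infinitely many of them on one smooth manifold. For this we use a closed chain of twists on two-bridge knots, which leads from the unknot back to the unknot and changes the framing. Each twist gives a torus surgery on the circle bundle. We arrange that one circle surgery absorbs all of them, so that the chain can be traversed repeatedly at no further cost.

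Ruberman also asked for simply connected examples with disconnected moduli space. We do not obtain these. Theorem~\ref{finite} takes a step in that direction, by giving an orientable example with finite fundamental group.

\section{Eta invariants of psc metrics}

\begin{notation}
We write $H=S^2\times S^2$. A \emph{structure} on a manifold means a $\pinp$ structure \cite{kt}, or a spin structure if the manifold is oriented. Our manifolds and bordisms carry structures, and $\cong$ denotes a diffeomorphism respecting them. A \emph{psc bordism} has a psc metric that is a product near the boundary. For a self-adjoint Dirac operator $D$, put $\xi(D)=\frac12(\eta(D)+\dim\ker D)$.
\end{notation}

We use the surgery theorem in the following form \cite{gl,sy,gajer}. If a bordism is built on a closed $d$--manifold with handles of index at most $d-2$, then each psc metric on that manifold extends to make it a psc bordism. Recall also that a path in $\psc(X)$ gives a psc bordism $X\times I$ between its endpoints. Invariants of psc bordism are thus locally constant on $\psc(X)$. A function on $\psc(X)$ that is locally constant and $\diff(X)$--invariant descends to a locally constant function on $\mpsc(X)$, and this is how we will distinguish components.

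A closed Riemannian $\pinp$ $4$--manifold $(X,g)$ has a self-adjoint twisted Dirac operator $D$ \cite{gilkey,stolz}. Write $\xi(X,g)=\xi(D)$. Twisting the structure by $w_1(X)$ changes the sign of $D$. The following facts come from the Atiyah--Patodi--Singer theorem \cite{aps1}; see \cite[Lemma~2.1]{bg} for the first and \cite{stolz} for the second.

\begin{lemma}\label{pin}
On psc metrics, $\xi(X,g)\in\R$ is invariant under $\pinp$ psc bordism. For any metric, its reduction modulo $2\Z$ depends only on the $\pinp$ bordism class of $X$.
\end{lemma}

If $Y$ is a closed spin psc $3$--manifold and $V$ is a flat unitary bundle, set $\rho(Y,V)=\xi(D_V)-\rk V\cdot\xi(D)$. This is invariant under psc bordisms over which $V$ extends \cite{aps2}, and so it is additive under connected sum.

For a closed spin psc $4$--manifold $(X,g)$ we use an elementary substitute for the periodic invariant of \cite{mrs}; compare also \cite{aw}. Let $\theta\in H^1(X;\Z)$ be represented by $f\colon X\to S^1$. Fix a spin structure on a second circle, and a unitary line bundle of degree one with connection on $S^1\times S^1$. Let $\LL$ be its pull-back to $X\times S^1$ by $f\times\mathrm{id}$. If the second circle has length $R$, the curvature of $\LL$ is $O(1/R)$. For a flat unitary bundle $V$ on $X$ and large $R$, put
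\[
\rho(X,g;\theta,V)=\xi(D_{\LL\otimes V})-\rk V\cdot\xi(D_{\LL}).
\]

\begin{lemma}\label{spin}
This number is independent of $f$ and of sufficiently large $R$. It is invariant under spin psc bordisms over which $\theta$ and $V$ extend.
\end{lemma}

\begin{proof}
For large $R$ both operators are invertible, by the Lichnerowicz formula. The derivative of the difference with respect to $R$ is then local, and it vanishes because $V$ is flat. Given a psc bordism $B$, extend $f$ over it and apply the Atiyah--Patodi--Singer theorem on $B\times S^1$. Both indices vanish for large $R$, and the local terms cancel. The case $B=X\times I$ gives independence of $f$.
\end{proof}

\section{Calculation for circle bundles}

Let $Y$ be a spin manifold with a real line bundle $\ell$, and let $P(Y)$ be the unit circle bundle of $\ell\oplus\R$. It has a section, which we use to lift loops from $Y$, and we call the fibre class $t$. The tangent bundle of $P(Y)$ is the pull-back of $TY\oplus\ell$. Since a line bundle has a canonical $\pinp$ structure, $P(Y)$ acquires a structure, and the induced spin structure on a fibre is the non-bounding one. A psc metric on $Y$ gives a locally product psc metric on $P(Y)$. The first formula below is due to Gilkey \cite{gilkey}. We include the argument because the choice of structure matters.

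\begin{lemma}\label{bundle}
Let $Y$ be a closed spin psc $3$--manifold.
\begin{enumerate}
\item If $\ell$ is non-trivial, then $\xi(P(Y))=\pm\rho(Y,\ell\otimes\C)$.
\item If $\theta$ is pulled back from $S^1$ and $V$ from $Y$, then $\rho(S^1\times Y;\theta,V)=\pm\theta(t)\rho(Y,V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\hat Y$ be the double cover defined by $\ell$, and let $\tau$ be the deck involution, acting on spinors pulled back from $Y$. Then $P(Y)$ is the quotient of $S^1\times\hat Y$ by $(s,y)\mapsto(-s,\tau y)$. In terms of the Pauli matrices, its operator is
\[
D=\sigma_1\otimes i\partial_s+\sigma_2\otimes D_{\hat Y},
\]
acting on periodic spinors with $\psi(-s)=\pm(\sigma_2\otimes\tau)\psi(s)$. For $j>0$, a spinor of this kind with Fourier modes $\pm j$ is determined by its $j$th mode, which is arbitrary. On that mode $\sigma_3$ anticommutes with $D$, so the spectrum is symmetric. On the constant mode the operator is $\pm(D_Y\oplus -D_{Y,\ell})$. This proves (1).

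In (2) the operators live on $T^2\times Y$. The eta invariant of such a product is the index on $T^2$, which is $\pm\theta(t)$, times the eta invariant on $Y$.
\end{proof}

For a knot $K\subset S^3$ and an even integer $n$, give the surgered manifold $S^3_n(K)$ the spin structure that extends over the trace of the surgery. Write $\mu$ for the meridian, $U$ for the unknot and $L_n=S^3_n(U)$. Let $\|x\|$ be the distance from $x\in\R$ to the nearest integer.

\begin{lemma}\label{lens}
There is a fixed sign $\varepsilon$ with the following property. Let $n\ne0$ be even, give $L_n$ the round metric, and let $\chi$ be a character with $\chi(\mu)=e^{2\pi i x}$. Then
\[
\rho(L_n,\chi)=\tfrac12\varepsilon\, n\|x\|^2.
\]
In particular $\xi(P(L_n))=\pm n/8$ when $\ell$ is non-trivial.
\end{lemma}

\begin{proof}
For a finite subgroup $F\subset SU(2)$, and the spin structure on $S^3/F$ given by the invariant framing, we have \cite{aps2,gilkeybook}
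\begin{equation}\label{spaceform}
\xi(D_V)=\pm\frac1{|F|}\sum_{1\ne h\in F}\frac{\tr V(h)}{2-\tr h},
\end{equation}
where the sign depends only on the orientation. Since $L_{-n}=-L_n$, we may assume that $n>0$. Take $F$ cyclic of order $n$. The meridian is a Hopf fibre, and it is non-bounding for the invariant framing. Our spin structure is therefore the other one, obtained by twisting with the character $\zeta\mapsto\zeta^{n/2}$. Now
\[
\sum_{\zeta^n=1,\ \zeta\ne1}\frac{1-\zeta^j}{|1-\zeta|^2}=\frac{j(n-j)}2\qquad(0\le j\le n).
\]
Choose $|x|\le\frac12$ and subtract the values at $j=n(\frac12+x)$ and $j=n/2$. The last assertion is the case $x=\frac12$, together with Lemma~\ref{bundle}.
\end{proof}

\begin{remark}
Surgery on a fibre of $P(L_{2p})$ gives a flip-spun lens space in the sense of \cite{ruberman}. With the framing dictated by our structure it has $\xi\equiv\pm p/4$ modulo $2\Z$. With the other framing it is a double and bounds. For odd $p$ the two manifolds are thus not diffeomorphic, contrary to the independence of framing stated in \cite[Theorem~6.4]{ruberman}. We do not use that theorem, and all our framings will be specified by structures.
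\end{remark}

\section{Surgery on circles and tori}

Let $X$ be a connected $4$--manifold and $\Gamma$ a finite list of orientation-preserving elements of $\pi_1(X)$. Represent them by disjoint circles. Each circle has a unique framing for which the structure extends over the trace of the surgery. Denote the result of these surgeries by $X_\Gamma$. Its fundamental group is $\pi_1(X)/\langle\!\langle\Gamma\rangle\!\rangle$.

Homotopic circles in a $4$--manifold are isotopic. Hence $X_{\Gamma,\delta}$ depends only on the conjugacy class of $\delta^{\pm1}$ in $\pi_1(X_\Gamma)$, and
\begin{equation}\label{spare}
X_{\Gamma,\delta}\cong X_\Gamma\cs H\qquad\text{if }\delta\in\langle\!\langle\Gamma\rangle\!\rangle.
\end{equation}
It follows that $X_\Gamma\cs H\cong X_{\Gamma'}\cs H$ whenever $\Gamma$ and $\Gamma'$ have the same normal closure and differ in only one entry.

\begin{lemma}\label{start}
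Let $Y$ be the connected sum of $r$ copies of $S^1\times S^2$, with standard generators $y_1,\dots,y_r$. Let $M$ be a connected $4$--manifold, and let $\Phi\colon\pi_1(P(Y))\to\pi_1(M)$ be a homomorphism respecting the orientation characters. Then surgery on $M\cs P(Y)$ along $t\Phi(t)^{-1}$ and the $y_i\Phi(y_i)^{-1}$ gives $M\cs rH$.
\end{lemma}

\begin{proof}
The manifold $P(Y)$ bounds $P(\natural_r\, S^1\times D^3)$, which has one $0$--handle, $r+1$ $1$--handles and $r$ $2$--handles. We therefore pass from $M$ to $M\cs P(Y)$ by adding these $1$-- and $2$--handles to $M\times I$. The $r+1$ further $2$--handles can be attached first, and after an isotopy they cancel the $1$--handles. The remaining $r$ attaching circles represent the images under $\Phi$ of relators. They are null-homotopic, so \eqref{spare} applies.
\end{proof}

Now let $T^2\times D^2\subset X$, with meridian $\m$. Call a primitive class in the boundary $3$--torus \emph{bounding} if a linear circle in that class inherits the bounding spin structure. The bounding classes are those on which a certain homomorphism $H_1(T^3)\to\Z/2$ is non-zero. If $T^2\times D^2$ is reglued with meridian $\m'$, the structure extends exactly when $\m'$ is bounding, and then it extends uniquely.

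The next lemma is a version, with control of the structures, of the round handle argument of Baykur and Sunukjian \cite{bs}. Related ways of undoing a torus surgery appear in \cite{iwase,gompf}.

\begin{lemma}\label{absorb}
Let $\gamma\in H_1(T^2\times\{1\})$ be primitive, and let $\m'$ be a bounding class equal to $\gamma$, $\m\pm\gamma$ or $\m\pm2\gamma$. Let $X'$ be obtained by regluing with meridian $\m'$. Put $\gamma'=\m$ if $\m'=\gamma$, and $\gamma'=\gamma$ otherwise. Then $X_\gamma\cong X'_{\gamma'}$, by a diffeomorphism that is the identity outside $T^2\times D^2$.
\end{lemma}

\begin{proof}
Write $T^2\times D^2=S^1\times V$, where $V$ is a solid torus with longitude $\gamma$. The regluing replaces $V$ by a solid torus $V'$ with meridian $\m'$, and $\gamma'$ is a longitude of $V'$.

Suppose first that $\m$ and $\m'$ meet once on $\partial V$. Then $V'$ is obtained by integral surgery on the core of $V$. Let $B=(V\times I)\cup h$ be the trace. Both meridians are bounding, so the spin structure extends over $B$. Split $S^1$ into intervals $I_1$ and $I_2$. The bordism $S^1\times B$, relative to the boundary, consists of a $2$--handle $I_1\times h$ and a $3$--handle $I_2\times h$. The level between these handles is obtained from the bottom by surgery on the core of $V$, and from the top by surgery on the core of $V'$. Both surgeries have the required framings, since the structure extends over $S^1\times B$.

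If $\m'=\m\pm2\gamma$, exactly one of $\gamma$ and $\m\pm\gamma$ is bounding. That class meets both $\m$ and $\m'$ once, and we apply the first case twice.
\end{proof}

Our torus surgeries will lie over twists of knots. Let $c$ be an unknot disjoint from $K$. Surgery on $c$ with coefficient $-1/j$ puts $j$ right-handed full twists into $K$, and adds $j\lk(K,c)^2$ to its framing \cite{gs}. We call the case $j=\pm2$ a \emph{double twist}. It respects our spin structures, since meridians remain bounding. We use two kinds of twisting circle.
\begin{itemize}
\item[(A)] $K$ is the torus knot $T(2,k)$ and $c$ is the braid axis. Then $\lk(K,c)=\pm2$, and $j$ twists turn $(T(2,k),n)$ into $(T(2,k+2j),n+4j)$.
\item[(B)] $K=K(e_1,\dots,e_{2h})$ bounds a linear plumbing of annuli having $e_i$ full twists, and $c$ encircles one annulus. Then $\lk(K,c)=0$, and a double twist changes one $e_i$ by $\pm2$.
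\end{itemize}
In each case $K$ has a $4$--plat diagram in which $c$ encircles a twist region \cite{bz}. The meridians of the two upper bridges generate the knot group both before and after the twisting.

The knots $K(1,\dots,1)$ and $K(-1,\dots,-1)$ are $T(2,\pm(2h+1))$, so these mirror images are related by double twists of type (B). The knot $K(1,-1)$ is the figure-eight knot $4_1$. As $T(2,\pm1)=U$, we obtain a chain of four double twists, of types (A), (B), (B), (A):
\begin{equation}\label{chain}
(U,n)\to(T(2,3),n+8)\to(4_1,n+8)\to(T(2,-3),n+8)\to(U,n+16).
\end{equation}
The determinants of these knots are $1,3,5,3,1$.

\section{The moduli space of a non-orientable manifold}

\begin{theorem}\label{nonor}
Let $M$ be a closed connected $\pinp$ $4$--manifold with a psc metric $g_0$. Suppose that $\pi_1(M)$ contains an orientation-reversing element $b$ of order two. Then
\[
\{\,\xi(M\cs H,g)\mid g\in\psc(M\cs H)\,\}=\xi(M,g_0)+2\Z,
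\]
and $\mpsc(M\cs H)$ has infinitely many components.
\end{theorem}

Following \eqref{chain} with the bundles $P(Y)$ would cost additional stabilizations. We avoid this by allowing the bundles in the middle of the chain to have non-trivial twisted Euler class.

\subsection{Construction of examples}

Let $K$ be a two-bridge knot, possibly trivial, and let $n$ be even. Consider a circle bundle $P\to S^3_n(K)$ with group $O(2)$ and non-orientable total space. Let $t$ be the fibre, and let $x\in\pi_1(P)$ lie over a meridian. Put $G=\pi_1(P)/\langle\!\langle x^2\rangle\!\rangle$, and let $G_+$ be its subgroup of orientation-preserving elements.

\begin{lemma}\label{group}
The group $G_+$ is abelian, $x$ acts on it by inversion, and $G_+/\langle t\rangle$ is cyclic of order dividing $\det K$.
\end{lemma}

\begin{proof}
The group $\pi_1(P)$ is generated by $t$ and lifts $x_1,x_2$ of two meridians. Each $x_i$ inverts $t$ and is conjugate to an element $x^{\pm1}t^j$, whose square is $x^{\pm2}$. So $x_1$ and $x_2$ are involutions in $G$. It follows that $G_+$ is generated by the commuting elements $t$ and $x_1x_2$, and that every element outside $G_+$ inverts both. Finally, the knot group modulo $\mu^2$ is dihedral of order $2\det K$, because the double branched cover of $K$ is a lens space. The group $G/\langle t\rangle$ is a quotient of it.
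\end{proof}

\begin{defn}
A \emph{marked bundle} over $(K,n)$ consists of $P$ and $x$ as above, a $\pinp$ structure on $P$ for which the fibre is non-bounding, and an element $\gamma$ generating $G_+$. It determines a manifold
\[
Z(P)=(M\cs P)_{xb^{-1},\,\gamma}.
\]
\end{defn}

The first surgery kills $x^2$, since $b^2=1$. Thus $Z(P)$ depends only on $\gamma^{\pm1}\in G$, and not on its lift to $\pi_1(P)$.

\begin{proposition}\label{step}
Let $(K,n)\to(K',n')$ be one of the steps in \eqref{chain}. For each marked bundle $P$ over $(K,n)$ there is a marked bundle $P'$ over $(K',n')$ with $Z(P')\cong Z(P)$.
\end{proposition}

\begin{proof}
The twisting circle $c$ has even linking number with $K$. The part of $P$ over a neighborhood of $c$ is therefore $T^2\times D^2$. Its boundary has a basis $\m,\lambda,t$, where $\lambda$ lifts the longitude of $c$. We write $G_+$ additively.

\begin{claim}
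The class $\lambda$ generates $G_+/\langle t\rangle$.
\end{claim}

To see this, take the group of the link $K\cup c$, and kill $\mu^2$ and the whole peripheral subgroup of $c$. The result is a quotient of the dihedral groups associated with both $K$ and $K'$. Their determinants are coprime, so it has order at most two. Hence $c$ normally generates the rotation subgroup for $K$, and therefore generates it. This proves the claim.

The order of $G_+/\langle t\rangle$ is $1$, $3$ or $5$, so each of its generators is $\pm\lambda$ or $\pm2\lambda$. After changing the sign of $\gamma$ if necessary, we have
\[
\gamma=\lambda+jt\qquad\text{or}\qquad\gamma=2\lambda+jt.
\]
In the second case we can take $j$ odd. Indeed, if $j$ is even then the cyclic group $G_+$ equals $2G_+$, so it has finite odd order, and we add this order to $j$. In either case $\gamma$ is represented by a primitive class on $T^2\times\{1\}$. Put
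\[
\m'=\m\pm2\gamma\qquad\text{or}\qquad\m'=\m\pm\gamma
\]
respectively, where the sign is chosen so that $\m'$ projects to the slope of the double twist. This class is bounding. In the first case it is congruent to $\m$ modulo $2$. In the second it is congruent to $\m+t$, and $t$ is non-bounding.

Let $P'$ be the result of regluing with meridian $\m'$. Since $\m'$ projects to a primitive class, the circle fibration extends over the new $T^2\times D^2$. So $P'$ is a circle bundle over $S^3_{n'}(K')$, and it has a $\pinp$ structure with non-bounding fibre. We keep the loops $x$ and $\gamma$. The groups $G/\langle\!\langle\gamma\rangle\!\rangle$ and $G'/\langle\!\langle\gamma\rangle\!\rangle$ are isomorphic, because $\m'-\m$ is a multiple of $\gamma$. Both thus have order two, and Lemma~\ref{group} shows that $\gamma$ generates $G'_+$. Hence $P'$ is a marked bundle. Lemma~\ref{absorb}, applied to $(M\cs P)_{xb^{-1}}$, gives $Z(P)\cong Z(P')$.
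\end{proof}

\subsection{Proof of Theorem~\ref{nonor}}

Start with $P_0=P(S^1\times S^2)$, where $\ell$ is non-trivial. This is the product of a Klein bottle with $S^2$, and it is a marked bundle over $(U,0)$ with $x=\mu$ and $\gamma=t$. Lemma~\ref{start}, with $\Phi(x)=b$ and $\Phi(t)=1$, gives $Z(P_0)\cong M\cs H$. Going $j$ times around \eqref{chain} produces a marked bundle $P_j$ over $(U,16j)$ with
\[
Z(P_j)\cong M\cs H.
\]

Let $j>0$. The bundle $P_j$ is classified by its twisted Euler class, which lies in
\[
H^2(L_{16j};\Z_\ell)\cong H_1(\Z/16j;\Z_\ell)=0.
\]
So $P_j$ is the bundle $P(L_{16j})$. Its structure differs from our standard one by a class in $H^1(P_j;\Z/2)$ that vanishes on the fibre, that is, by $0$ or $w_1$. By Lemma~\ref{lens}, it has a psc metric with $\xi=\pm2j$. The manifold $Z(P_j)$ is obtained from $M\sqcup P_j$ by adding a $1$--handle and two $2$--handles. The surgery theorem and Lemma~\ref{pin} now give a psc metric $g_j$ on $M\cs H$ with
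\[
\xi(M\cs H,g_j)=\xi(M,g_0)\pm2j.
\]

If we twist the structure on every bundle in the construction by $w_1$, the same argument applies and gives the opposite sign. The case $j=0$ is realized by the connected sum metric. Hence every value in $\xi(M,g_0)+2\Z$ occurs, and Lemma~\ref{pin} excludes all others.

Finally, $M\cs H$ has finitely many $\pinp$ structures. The maximum of $|\xi|$ over these is a locally constant, diffeomorphism-invariant function on $\psc(M\cs H)$. We have shown that it is unbounded. \qed

\section{Orientable manifolds and torsion of higher order}

\begin{theorem}\label{general}
Let $M$ be a closed connected $4$--manifold. The moduli space $\mpsc(M\cs kH)$ has infinitely many components in each of the following cases.
\begin{enumerate}
\item $M$ is $\pinp$ and admits a psc metric, $\pi_1(M)$ contains an orientation-reversing element $b$ of finite order, and $k\ge4$.
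\item $M=(S^1\times S)\cs N$, where $S\ne S^3$ is a spherical space form and $N$ is spin and admits a psc metric, and $k\geq3$.
\item $M$ is spin and admits a psc metric, $b_1(M)=1$, and $k\ge3$. Moreover $\pi_1(M)$ contains commuting elements $a$ and $b$, where $a$ has infinite order in homology, and $b$ has finite order and survives in some finite quotient.
\end{enumerate}
The bound $k\ge2$ suffices in (2) if $|\pi_1(S)|$ is even, and in (3) if $b$ has order two.
\end{theorem}

Each hypothesis on $M$ is preserved by adding $H$, so it is enough to treat the smallest $k$. In case (1) put $a=1$. In case (2) let $a$ be the circle factor and let $b\in\pi_1(S)$ be non-trivial, of order two if possible. Let $p$ be the order of $b$.

\subsection{Construction of examples}

Let $Y$ be a closed connected spin $3$--manifold with a homomorphism $\alpha\colon\pi_1(Y)\to\Z/p$. In case (1) the number $p$ is even, and we take $\ell$ to be the line bundle defined by $\alpha$ modulo $2$. In the other cases $\ell$ is trivial. Put $X(Y)=M\cs P(Y)$, and define
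\[
\Phi\colon\pi_1(X(Y))\to\pi_1(M)
\]
to be the identity on $\pi_1(M)$, with $\Phi(t)=a$ and $\Phi(y)=b^{\alpha(y)}$ for $y\in\pi_1(Y)$. This homomorphism respects the orientation characters.

We apply this to $S^3_n(K)$ and to $S^3_n(K)\cs L_{n'}$, where $K$ is an oriented two-bridge knot and $n,n'$ are multiples of $2p$. Write $\mu'$ for the meridian in $L_{n'}$, and set $\alpha(\mu)=1$ and $\alpha(\mu')=2$. Place the base point and the second summand at a point of $\mu$. Choose $\nu$ in the commutator subgroup of the knot group so that $\mu$ and $\nu$ generate that group. For example, given a $4$--plat diagram, slide $\mu$ to an upper bridge and let $\nu\mu$ be the meridian of the other upper bridge. Define
\[
\Gamma=(\mu b^{-1},\ t,\ \nu)\quad\text{in case (1)},\qquad
\Gamma=(\mu b^{-1},\ t\nu a^{-1})\quad\text{in cases (2) and (3)}.
\]
If the summand $L_{n'}$ is present, add the entry $\mu'b^{-2}$.

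The list $\Gamma$ normally generates $\ker\Phi$. This is immediate in case (1). In the other cases, both $t$ and $a$ commute with $\mu=b$ in the quotient by $\Gamma$, and hence so does $\nu$. The image of the knot group is then abelian, so that $\nu=1$ and $t=a$.

Denote $X(Y)_\Gamma$ by $W(K,n)$ or $W(K,n,n')$. By the observation following \eqref{spare}, its connected sum with $H$ is independent of $\nu$.

\begin{proposition}\label{moves}
\begin{enumerate}
\item Suppose that a double twist of type (A) or (B), along a circle $c$ with $\alpha(c)=0$, turns $(K,n)$ into $(K_1,n_1)$. Then
\[
W(K,n)\cs H\cong W(K_1,n_1)\cs H,\qquad W(K,n,n')\cs H\cong W(K_1,n_1,n')\cs H.
\]
\item For all odd $k$ we have $W(T(2,k),n,n')\cs H\cong W(T(2,k+2n'),n+4n')\cs2H$.
\end{enumerate}
\end{proposition}

\begin{proof}
In both parts we perform a Dehn surgery on a curve $c\subset Y$ with $\alpha(c)=0$, obtaining a manifold $Y'$. In (1) it is the double twist.

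In (2), let $c$ be an unknot whose spanning disc meets the two strands of the twist region and one strand of the $n'$--framed unknot. Arrange that the latter has the opposite direction, so that $\alpha(c)=2-2=0$. Do $0$--surgery on $c$, which respects the spin structure. Slide the two strands over the $n'$--framed unknot, and cancel that unknot against $c$. This inserts $n'$ full twists in the two strands, and shows that $Y'=S^3_{n+4n'}(T(2,k+2n'))$.

In each part $\alpha$ extends to $Y'$, and $X(Y')$ is obtained from $X(Y)$ by a surgery on the torus over $c$. Apply Lemma~\ref{absorb}, with $\gamma$ the longitude of $c$, and with $\m'=\m\pm2\gamma$ in (1) and $\m'=\gamma$ in (2). If $c'$ denotes the dual knot, we get
\[
X(Y)_{\Gamma,c}\cong X(Y')_{\Gamma,c'}.
\]
The left side is $X(Y)_\Gamma\cs H$ by \eqref{spare}. Choose $\mu$ and $\nu$ near the upper bridges, where nothing has changed. Then in (1) the list $\Gamma$ is of the prescribed form for $Y'$. In (2) it is of that form with one extra entry. The extra entry and $c'$ lie in $\ker\Phi$, so \eqref{spare} identifies the right side as claimed.
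\end{proof}

Put $q=2p$. Applying part (2) twice gives
\[
W(T(2,k),n,n')\cs H\cong W(T(2,k+2q),n+4q,n'-q)\cs H.
\]
Part (1) lets us replace a torus knot $T(2,k)$ by its mirror image, using double twists of type (B). Thus $W\cs H$ is unchanged along the chain
\begin{align*}
(T(2,1),n,n')&\to(T(2,2q+1),n+4q,n'-q)\\
&\to(T(2,-2q-1),n+4q,n'-q)\to(T(2,-1),n+8q,n'-2q).
\end{align*}
Iterating, we have $W(U,8qj,-2qj)\cs H\cong W(U,0,0)\cs H$ for every $j>0$. Take $\nu=1$ for the unknot. Lemma~\ref{start} and \eqref{spare} then give
\begin{equation}\label{fixed}
W(U,8qj,-2qj)\cs H\cong
\begin{cases}
M\cs4H&\text{in case (1)},\\
M\cs3H&\text{in cases (2) and (3)}.
\end{cases}
\end{equation}
When $p=2$, every twisting circle in \eqref{chain} lies in $\ker\alpha$, and the second summand is not needed. In cases (2) and (3) we then obtain
\begin{equation}\label{fixedtwo}
W(U,16j)\cs H\cong W(U,0)\cs H\cong M\cs2H.
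\end{equation}

\subsection{Proof of Theorem~\ref{general}}

Give $Y_j=L_{8qj}\cs L_{-2qj}$ a psc metric by the connected sum construction. If $\chi$ is the character of $\Z/p$ taking $1$ to $e^{2\pi ix}$, Lemma~\ref{lens} gives
\begin{equation}\label{growth}
\rho(Y_j,\chi\circ\alpha)=\varepsilon\,qj\,\bigl(4\|x\|^2-\|2x\|^2\bigr).
\end{equation}
The expression in parentheses is zero for $\|x\|\le\frac14$ and positive otherwise. In the situation of \eqref{fixedtwo} use $Y_j=L_{16j}$ instead, for which the non-trivial character gives $2\varepsilon j$.

Fix a psc metric $g_0$ on $M$. In case (2), let it be the connected sum of a product metric on $S^1\times S$ and a psc metric on $N$. By the surgery theorem, the manifold in \eqref{fixed} or \eqref{fixedtwo} has a metric $g_j$ that is psc bordant to $(M,g_0)\sqcup P(Y_j)$. The homomorphism $\Phi$ extends over the bordism, and it identifies the fundamental group of the new end with $\pi_1(M)$.

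In case (1), Lemmas~\ref{pin} and~\ref{bundle}, with $x=\frac12$ in \eqref{growth}, give $\xi(g_j)=\xi(M,g_0)\pm qj$. We conclude as in Theorem~\ref{nonor}.

In cases (2) and (3), choose a finite quotient $F$ of $\pi_1(M)$ in which $b$ survives. In (2) use the projection to $F=\pi_1(S)$. Let $V$ be the flat bundle given by the regular representation of $F$. The eigenvalues of $b$ on $V$ are all the roots of unity of some order greater than one, so one of them has $\|x\|>\frac14$. By Lemmas~\ref{spin} and~\ref{bundle},
\[
\rho(g_j;\theta,V)=\rho(M,g_0;\theta,V)\pm\theta(a)\,jr
\]
for every $\theta\in H^1(M;\Z)$, where $r>0$ is independent of $j$ and $\theta$.

Let $s(g)$ be the infimum of the non-zero values of $|\rho(g;\theta,V)|$ as $\theta$ ranges over primitive classes, or zero if there are none. In case (3) there are only two primitive classes, and both are non-zero on $a$, so $s(g_j)\to\infty$. In case (2) we have $\rho(M,g_0;\theta,V)=\pm\theta(a)\rho(S,V)$, since $V$ is trivial over $N$. Thus $\rho(g_j;\theta,V)=\theta(a)r_j$ with $|r_j|\to\infty$, and again $s(g_j)\to\infty$.

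The definition of $s$ involves an orientation, a spin structure and a homomorphism from the fundamental group to $F$. There are finitely many such choices. The maximum of $s$ over them is locally constant, diffeomorphism-invariant and unbounded. \qed

\section{An orientable example with finite fundamental group}

The orientable examples above depend on a non-zero class in $H^1$. A mod $2$ index allows us to do without one, although it distinguishes only two components.

\begin{theorem}\label{finite}
There is a closed spin $4$--manifold $X$ such that $\pi_1(X)$ is the binary icosahedral group and $\mpsc(X)$ is disconnected.
\end{theorem}

\begin{proof}
Let $\pi\subset SU(2)$ be the binary icosahedral group. It has exactly two irreducible representations $V_1,V_2$ of dimension two. They are quaternionic, and they have isomorphic restrictions to the Sylow $2$--subgroup $Q_8$.

On a spin $5$--manifold $B$ with a map to $B\pi$, the operators $iD_{V_1}$ and $iD_{V_2}$ are real and skew-adjoint. Let $\iota(B)\in\Z/2$ be the sum of the dimensions of their kernels. For closed $B$ this defines a homomorphism on $\Omega_5^{\mathrm{Spin}}(B\pi)$ \cite{as}. It vanishes on the image of $\Omega_5^{\mathrm{Spin}}(BQ_8)$. By the transfer, that image is everything after localizing at $2$, so $\iota$ vanishes on closed manifolds.

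If $B$ has psc boundary $(X,g)$, attach a cylindrical end and use $L^2$ kernels. The operators are Fredholm, and the mod $2$ index is additive under gluing along psc boundaries. Hence $\iota(X,g)=\iota(B)$ is independent of $B$. It is invariant under psc bordism over $B\pi$, and it vanishes if $g$ extends to a psc metric on $B$.

Let $\Sigma=S^3/\pi$. Since $H_1(\pi)=H_2(\pi)=0$, we have $\Omega_3^{\mathrm{Spin}}(B\pi)\cong H_3(\pi)$. The covering $S^3/Q_8\to\Sigma$ has degree $15$, so there is a spin $4$--manifold $A$ over $B\pi$ with
\[
\partial A=15\,\Sigma\ \sqcup\ -S^3/Q_8.
\]
Give the boundary the round metric. The characters of $V_1$ and $V_2$ differ, by $\pm\sqrt5$, on just four conjugacy classes. These have $12$ elements each and traces $(\pm1\pm\sqrt5)/2$. Formula \eqref{spaceform} gives
\[
\rho(\Sigma,V_1)-\rho(\Sigma,V_2)=\pm\frac{12\sqrt5}{120}\Bigl(\frac2{3-\sqrt5}-\frac2{3+\sqrt5}+\frac2{5-\sqrt5}-\frac2{5+\sqrt5}\Bigr)=\pm\frac35.
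\]
The corresponding difference for $S^3/Q_8$ is zero. By the Atiyah--Patodi--Singer theorem, the two twisted indices on $A$ differ by $\pm9$. On $S^1\times A$, with the non-bounding structure on the circle, the harmonic spinors are those on $A$ of both chiralities. Therefore $\iota(S^1\times\partial A)=1$.

Surgeries on $0$--spheres and circles turn $S^1\times\partial A$ into a connected psc manifold $X_1$ whose map to $B\pi$ induces an isomorphism of fundamental groups. It still has $\iota=1$. Let $X_0$ be the boundary of a spin $5$--dimensional handlebody built from a finite presentation of $\pi$. By the surgery theorem it has a psc metric with $\iota=0$. Both manifolds represent zero in $\Omega_4^{\mathrm{Spin}}(B\pi)$. By Kreck's stable classification \cite[Theorem~C]{kreck}, there are $k_0,k_1$ with $X_0\cs k_0H\cong X_1\cs k_1H$.

This manifold $X$ thus has psc metrics with both values of $\iota$. It has one spin structure for each orientation, $\iota$ does not depend on the orientation, and automorphisms of $\pi$ permute $V_1$ and $V_2$. So $\iota$ is invariant under $\diff(X)$.
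\end{proof}

\section{Concluding Remarks}

Theorem~\ref{nonor} realizes all possible eta invariants after one stabilization, but we do not know whether that stabilization is needed. In particular, we cannot decide whether $\mpsc(\RP^4)$ has infinitely many components, as it does for the higher-dimensional spherical space forms treated in \cite{bg}. We also have no reason to think that the bounds on $k$ in Theorem~\ref{general} are sharp.

All of our invariants require torsion in the fundamental group, and all are invariants of concordance. Ruberman's question about simply connected manifolds is therefore left open. So are two intermediate questions: whether an orientable $4$--manifold with finite fundamental group can have infinitely many components in its moduli space, and whether concordant metrics on a $4$--manifold can lie in different components of $\mpsc$.

\end{document}
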